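\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Int}{\mathop{\rm Int}}
\newcommand{\head}[1]{\par\medskip\noindent{\bf #1.}\hspace{2mm}}
\newcommand{\pf}{\par\medskip\noindent{\it Proof}.\hspace{2mm}}
\newcommand{\step}[1]{\par\smallskip\noindent{\it Step #1.}\hspace{1mm}}
\newcommand{\eop}{\hfill$\Box$\par\medskip}

\begin{document}

\begin{center}
{\LARGE A parametric $h$-principle and flexibility of Hamiltonian loops with compact support on overtwisted symplectic manifolds}\\[10pt]
Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}
In this paper a full parametric $h$-principle with compact support is proved for symplectic forms on two classes of noncompact manifolds: those which contain the symplectization of an overtwisted ball and, in dimension at least six, those which have an overtwisted negative end and a positive end. It follows that the cobordisms constructed by Eliashberg and Murphy are unique in their formal class. We also determine the weak homotopy type of the compactly supported symplectomorphism groups of their completions in terms of smooth topology, and decide which loops of diffeomorphisms are homotopic to Hamiltonian loops. The main point is to create symplectic area by a Lutz twist along a movable submanifold of codimension two.
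\end{abstract}

\section{Introduction}

Gromov proved in 1969 that symplectic forms on an open manifold satisfy the $h$-principle ([Gr1]). His homotopies are uncontrolled at infinity, so Moser's argument does not apply to them, and they say nothing about isotopy classes of forms or about symplectomorphism groups. Most of what is known on these questions is rigidity, obtained from pseudo-holomorphic curves ([Gr2]). For example, a Hamiltonian loop $\phi$ on a closed symplectic manifold $V$ induces the zero map $\partial_\phi:H_*(V,\mathbb{Q})\to H_{*+1}(V,\mathbb{Q})$, where $\partial_\phi$ sends a cycle to its trace under the loop ([LMP][Mc]; see [AMS] for integer coefficients). Under a semi-positivity assumption, Lu [Lu] extended Gromov--Witten invariants and this rigidity to compactly supported loops on geometrically bounded manifolds. This leaves the question of what happens on noncompact symplectic manifolds which are not geometrically bounded.

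The basic examples have ends modelled on overtwisted contact manifolds. Overtwisted contact structures satisfy a parametric $h$-principle ([El][BEM]). On the symplectic side, Eliashberg and Murphy [EMu] proved the {\it existence} of Liouville structures on cobordisms with overtwisted negative boundary; see [BM] for a further development. Murphy [Mu] found closed exact Lagrangians in overtwisted symplectizations, and Casals, Keating and Smith [CKS] found smoothly nontrivial compactly supported symplectomorphisms of them. Flexible Weinstein structures were classified in [CE]. To our knowledge there was no uniqueness theorem for these cobordisms outside the Weinstein category, and no theorem for arbitrary families of symplectic forms.

In this paper we prove both. Let $(V,\omega)$ be connected of dimension $2n\ge6$, with an overtwisted negative end and a positive end. The form need not be exact, and the other ends are arbitrary. We show that {\it the inclusion
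\[
\{\mbox{symplectic forms }\omega+d\beta\}\hookrightarrow\{\mbox{nondegenerate $2$-forms }\omega+\gamma\},
\]
where $\beta$ and $\gamma$ have compact support, is a weak homotopy equivalence} (Theorems 5.3 and 6.1). This is deduced from Theorem 4.1, which holds in all dimensions $2n\ge4$, and in which the symplectization of an overtwisted ball plays the role that the overtwisted disc has in [BEM]. As consequences, Liouville cobordisms with overtwisted negative boundary are classified by their formal data (Corollary 5.4), and a compactly supported loop of diffeomorphisms is homotopic to a Hamiltonian loop exactly when two evident topological obstructions vanish (Corollary 6.2). In particular the rigidity theorem of [Lu] fails without geometric boundedness (Example 6.4).

The difficulty is the following. Gromov's theorem solves the problem outside a point. To close the hole one has to find a prescribed symplectic collar of a hypersurface inside $V$, although only an arbitrarily thin part of it is known to be there. We proceed as follows. The cone $Q$ over a contact disc of codimension two is a symplectic submanifold with boundary, so it can be moved until it crosses the thin collar. A Lutz twist along the disc replaces the normal discs of $Q$ by cylinders of any area. If the contact manifold is overtwisted, this does not change its symplectization. Hence the thick collar was already present in $V$.

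Several ingredients are borrowed. Lemma 2.4 is Gromov's Nash-type twisting argument ([Gr3, \S3.4.2], [EMi, \S12.1]), and Lemma 2.5 is an application of [BEM]. Adding area normal to a symplectic submanifold is the idea of inflation ([LM]). The reduction of an $h$-principle to a statement about collars is in the spirit of [Ku].

The paper is arranged as follows. In \S2 we give the definitions, the results we quote, and three lemmas. In \S3 we construct the collars. The $h$-principle in the presence of an overtwisted tube is proved in \S4. Manifolds with an overtwisted negative end, and cobordisms, are treated in \S5. In \S6 we study the symplectomorphism groups and Hamiltonian loops.

\section{Definitions and Lemmas}

Throughout, $\dim V=2n\ge4$, all families are smooth, and contact structures are cooriented. ``Near $X$'' means on some neighbourhood of $X$; for a family the neighbourhood is taken in the product with the parameter space. Embeddings and forms given on a closed set are understood to be given near it. A family is compactly supported if the supports lie in one compact set. Homotopies are stationary near their ends, and $Z$ denotes a compact convex set of parameters. The space $\mathcal J$ of nondegenerate skew forms on $\R^{2n}$ inducing a given orientation is homotopy equivalent to $SO(2n)/U(n)$, so it is connected and simply connected.

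\head{Definition 2.1}{\it Fix a closed $2$-form $\Omega$ on $V$. A {\rm formal structure} is a pair $F=(\beta,\eta)$ of a $1$-form and a nondegenerate $2$-form. It is {\rm genuine} where $\eta=\Omega+d\beta$.}\medskip

An isotopy $\phi_t$ with generating field $X_t$ deforms a formal structure through
\begin{equation}
\Bigl(\phi_t^*\beta+\int_0^t\phi_u^*\iota_{X_u}\Omega\,du,\ \ \phi_t^*\eta\Bigr).
\end{equation}
By Cartan's formula, genuine structures stay genuine.

\head{Definition 2.2}{\it Let $B$ be a closed $(2n-1)$-ball with a contact form $\alpha$. A {\rm tube} in $(V,\eta)$ is a properly embedded copy of $\R\times B$ on which $\eta=d(e^s\alpha)$. {\rm Negative} and {\rm positive half-tubes} are defined likewise with $(-\infty,0]\times B$ and $[0,\infty)\times B$. They are called {\rm overtwisted} if $\Int B$ is overtwisted.}\medskip

We use the following known results.

\begin{description}
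\item[(G)] ([Gr1], [EMi, \S\S4.7, 7.2, 10.2].) {\it Let $N$ be $S^{2n-1}\times\R$, or a compact connected $2n$-manifold with one interior point removed. A family $F_z$, $z\in D^k$, of formal structures on $N$ which is genuine near $\partial N$ and for $z$ near $\partial D^k$ is homotopic to a genuine family, by a homotopy stationary near $\partial N$ and near $\partial D^k$.} (One solves the problem near the union of $\partial N$ and a spine, and compresses $N$ into this neighbourhood; formula (1) keeps track of $\beta$.)
\item[(B1)] ([BEM, Theorem 1.1].) {\it An almost contact structure which is contact near a closed set $A$ is homotopic, relative to a neighbourhood of $A$, to a contact structure.}
\item[(B2)] ([BEM, Theorem 1.2].) {\it Let $A$ be closed with connected complement. Suppose a path of almost contact structures joins two contact structures, and is constant near $A$ and near an overtwisted disc disjoint from $A$. Then it is homotopic, relative to its ends and to a neighbourhood of $A$, to a path of contact structures.}
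\item[(C)] ([CMP]; see also [EMu, \S1].) {\it For $n\ge3$ there is a Liouville cobordism structure on $[0,1]\times S^{2n-1}$ whose positive boundary is the standard contact sphere and whose negative boundary is overtwisted.}
\end{description}

An overtwisted manifold contains any finite number of disjoint overtwisted balls ([BEM, Corollary 1.4]). So the interior of an overtwisted tube contains two disjoint overtwisted tubes.

\head{Lemma 2.3}{\it Let $\ell\subset V$ be a properly embedded line, $\omega$ a symplectic form near $\ell$, and $\eta_z$, $z\in Z$, nondegenerate $2$-forms on $V$. Let $C\subset Z\times\ell$ be closed with relatively compact complement. Assume that $\eta_z=\omega$ near $C$, and that on $TV|_\ell$ the family $\eta_z$ is homotopic to $\omega$ through nondegenerate forms, relative to a neighbourhood of $C$. Then there is a compactly supported family of isotopies, fixing $\ell$ pointwise and trivial near $C$, whose time-one maps satisfy $\psi_z^*\eta_z=\omega$ on $TV|_\ell$. If $\eta_z$ is closed for $z$ near a closed set $Z'$, we can also arrange $\psi_z^*\eta_z=\omega$ near $Z'\times\ell$.}

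\pf The linear maps fixing a nonzero vector act transitively on the nondegenerate skew forms. So the homotopy is induced by a path of automorphisms of $TV|_\ell$ which fix $T\ell$ and are trivial near $C$. Realize this path by an isotopy in a tubular neighbourhood. This proves the first claim. If $\eta_z$ is closed, the radial homotopy formula gives a primitive of $\psi_z^*\eta_z-\omega$ which vanishes to second order along $\ell$ and identically near $C$. Apply Moser's argument to the linear interpolation, and cut off the vector field away from $Z'\times\ell$.\eop

\head{Lemma 2.4}{\it Let $Q=\R\times D^{2n-3}$, let $\omega_z$, $z\in Z$, be symplectic forms on $V$, and let $f_z:Q\to V$ be proper embeddings which coincide outside a compact set. Let $\gamma_{z,\tau}$, $\tau\in[0,1]$, be $1$-forms on $Q$, independent of $\tau$ outside a compact set $E\subset Z\times Q$, such that all $d\gamma_{z,\tau}$ are symplectic and $d\gamma_{z,0}=f_z^*\omega_z$. Then for every neighbourhood $N$ of $E$ there are embeddings $f'_z$, arbitrarily $C^0$-close to $f_z$ and equal to $f_z$ outside $N$, with $f_z'^*\omega_z=d\gamma_{z,1}$.}

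\pf Let $x_i$ be the coordinates of $Q$ and put $v_i=\chi x_i$, where $\chi$ has compact support in $N$ and equals $1$ near $E$. Subdivide $[0,1]$ finely. Each increment of $\gamma$ has the form $\sum u_i\,dv_i$, where the $u_i$ are $C^1$-small and supported in $E$. Adding the terms one at a time keeps the forms symplectic. So it suffices to realize a single increment $du\wedge dv$.

The normal bundle of the family is trivial. By the symplectic neighbourhood theorem, over a large compact $Q'\subset Q$ the maps $f_z$ extend to symplectic embeddings $\hat f_z$ of $(Q',f_z^*\omega_z)\times D^2_\delta$, which meet $f_z(Q)$ only along the zero section. Here $D^2_\delta$ is a small disc. Any bounded square has an area preserving immersion $\Theta$ into $D^2_\delta$ with $\Theta(0)=0$: in polar coordinates with area form $dP\wedge d\theta$, take $(P,\theta)=(\delta'+u/m,\,mv)$ with $\delta'$ small and $m$ large, and translate. The embedding $x\mapsto\hat f_z(x,\Theta(u,v))$ induces the form $f_z^*\omega_z+du\wedge dv$. It equals $f_z$ outside $N$, and it is close to $f_z$ if $\delta$ is small.\eop

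Let $\alpha_0$ be the standard contact form on $\R^{2n-3}$, and let $D(b)\subset\R^{2n-3}$ be the closed ball of radius $b$. Give $\R^{2n-3}\times\R^2$ the standard form $\alpha_0+\rho\,d\theta$, where $\rho$ is half the squared radius in $\R^2$. By contact dilation, its bounded subsets embed in every contact manifold of the same dimension.

Now let $(B,\xi)$ be an overtwisted ball. Let $O$ be such a chart containing $\Gamma=D(b)\times\{0\}$, whose closure misses $\partial B$ and some overtwisted disc. For small $\delta>0$ set
\[
B^\sharp=(B\setminus\Gamma)\cup\bigl(\Int D(b)\times S^1\times\{-\infty<\rho<\delta\}\bigr),
\]
glued along $0<\rho<\delta$. The form $\alpha_0+\rho\,d\theta$ is contact for all real $\rho$, so $B^\sharp$ is a (Hausdorff) contact manifold. Denote its contact structure by $\xi^\sharp$.

\head{Lemma 2.5}{\it For every compact $C\subset B^\sharp$, a neighbourhood of $C\cup\partial B$ has a contact embedding into $B$ which is the identity near $\partial B$.}

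\pf A compactly supported multiple of $\partial_\rho$ in the second piece has a flow $\phi_t$ with $\phi_1(C)\subset B\setminus\Gamma$. On $B\setminus\Gamma$ the contact structures $\xi_t=(\phi_t)_*\xi^\sharp$ start at $\xi$ and equal $\xi$ near $B\setminus O$. Take $\tau:B\to[0,1]$ equal to $0$ near $\Gamma$ and to $1$ near $\phi_1(C)$. Then $m\mapsto\xi_{t\tau(m)}(m)$ is a path of almost contact structures on all of $B$. Its endpoint is contact near $\phi_1(C)\cup(B\setminus O)$. By (B1) we obtain a contact structure $\xi'$ which equals $\xi_1$ near $\phi_1(C)$ and is formally homotopic to $\xi$ relative to $B\setminus O$. By (B2) and Gray's theorem, a diffeomorphism which is the identity near $\partial B$ carries $\xi'$ to $\xi$. Compose it with $\phi_1$.\eop

\section{Boxes and Collars}

Let $M=\R\times\R^{2n-3}$, with points $x=(s,y)$ and Liouville form $\lambda=e^s\alpha_0$. Put $Q(b)=[-b,b]\times D(b)$. Our local symplectic model is $(M\times\R^2,\,d\lambda+dp\wedge dq)$. The next proposition is the key to the paper. It says that an arbitrarily thin box standing on the frontier of $U$ can be replaced by a thick one.

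\head{Proposition 3.1}{\it Let $\omega_z$, $z\in Z$, be symplectic forms on $V$ with a common overtwisted tube $T=\R\times B$, and let $U\supset T$ be open and connected. Put $R=[-2a,2a]\times[-a,\varepsilon]$, where $0<\varepsilon<a$. Let $j:Q(3a)\times R\to V\setminus T$ be an embedding which is symplectic for every $\omega_z$ and satisfies $j^{-1}(U)=\{q>0\}$. Then there is a family of symplectic embeddings
\[
j_z:Q(a)\times[-a,a]^2\to(V,\omega_z)
\]
such that $j_z=j$ near $\{q\le0\}$ and $j_z^{-1}(U)=\{q>0\}$.}

\pf Choose a chart $O\subset B$ as in \S2 containing $D(4a)\times\{0\}$. After reparametrizing the tube we may assume $\alpha=\alpha_0+\rho\,d\theta$ on $O$. Put $\Gamma=D(2a)\times\{0\}$ and $Q=\R\times\Gamma\subset T$, and let $\ell=\R\times\{0\}$ be the core line of $Q$. Let $w\in\R^2$ be the point with polar coordinates $P=|w|^2/2=e^s\rho$ and $\theta$. Then $(x,w)\in M\times\R^2$ are symplectic coordinates on $\R\times O$. Write
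\[
w_0=(0,\varepsilon/2)\in R,\qquad\nu(x,w)=j(x,w_0+w),\qquad I=\ell\cap\{|s|\le3a\}.
\]
In Steps 1--4 we move $Q$ so that it crosses the thin box in one flat slice.

\step{1} Let $X$ be the image of $j$. The part of $\partial X$ lying in $U$ is connected, so $U\setminus X$ is connected. Insert the following null-homotopic detour in $\ell$: go within $U\setminus X$ to one end of $\nu(I)$, cross $X$ along $\nu(I)$, return around $X$ to that end, and retrace the first path. Perturb the result to be embedded, and parametrize it so that the crossing is $\nu|_I$. Since $2n\ge4$, homotopic arcs are isotopic. By the uniqueness of oriented tubular neighbourhoods we get a compactly supported isotopy $h_t$ of $U$ such that
\[
h_1=\nu\ \mbox{ near }I,\qquad h_1(\ell)\cap X=\nu(I).
\]

\step{2} The forms $h_t^*\omega_z$ equal the form of the tube near the subset $C$ of $Z\times[0,1]\times\ell$ on which $t=0$, or $|s|$ is large, or $t=1$ and $|s|\le3a$. This set has two contractible components, so collapsing it gives a space homotopy equivalent to a circle. Since $\pi_1\mathcal J=0$, Lemma 2.3 applies in $U$. The resulting maps $\Phi_{z,t}=h_t\circ\psi_{z,t}$ are symplectic near $\ell$, and they agree with $h_t$ on $\ell$ and near $C$. Choose $L>3a$ so that they are the identity on $T\cap\{|s|\ge L\}$.

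\step{3} For $\kappa:\R\to(0,1]$ define $c_\kappa:Q\to Q$ by $c_\kappa(s,y)=(s,\kappa(s)y)$. Let $\kappa'$ be a very small constant for $|s|\le L$, and $1$ for $|s|\ge L+1$. Let $\kappa''$ be $1$ for $|s|\le2a$, and equal to $\kappa'$ for $|s|\ge5a/2$. We move $Q$ in three stages:
\begin{description}
\item[(i)] through $c_\kappa$, with $\kappa$ going linearly from $1$ to $\kappa'$;
\item[(ii)] through $\Phi_{z,t}\circ c_{\kappa'}$;
\item[(iii)] through the maps equal to $\nu\circ c_\kappa$ for $|s|\le3a$ and to $\Phi_{z,1}\circ c_{\kappa'}$ elsewhere, with $\kappa$ going linearly from $\kappa'$ to $\kappa''$.
\end{description}
If the constant is small enough, then in (iii) the part $|s|>3a$ is mapped off $X$, and so all these maps are embeddings. Call the whole isotopy $f_{z,t}$, $t\in[0,1]$. It satisfies $f_{z,t}^*\omega_z=d\,c_{\kappa_t}^*\lambda$ for a path of functions $\kappa_t$.

Apply Lemma 2.4 in $U$, with parameters $(z,t)$, to the forms $c_{(1-\tau)\kappa_t+\tau}^*\lambda$. They are independent of $\tau$ for $t$ near $0$, for $|s|>L+1$, and for $t=1$, $|s|<2a$. We obtain a compactly supported isotopy $f'_{z,t}:Q\to U$, starting at the inclusion, such that $f_{z,t}'^*\omega_z=d\lambda$, and $f'_{z,1}=\nu$ for $|s|\le3a/2$. The set $f_{z,1}(Q\cap\{|s|\ge3a/2\})$ has positive distance from $j(Q(a)\times R)$. Hence, if the approximation is close enough,
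\begin{equation}
f'_{z,1}(Q)\cap j(Q(a)\times R)=j(Q(a)\times\{w_0\}).
\end{equation}

\step{4} We extend $f'_{z,t}$ to a Hamiltonian isotopy. The $1$-form $\omega_z(\partial_tf'_{z,t},\cdot)$, defined along $f'_{z,t}(Q)$, pulls back to a closed form with compact support on $Q$. This has a primitive which is $0$ for $s\ll0$ and a constant $c(z,t)$ for $s\gg0$. Let $G$ be the product of a function of $s$ and a bump function on $\Int B$, such that $G=0$ for $s\le0$ and $G=1$ near $Q\cap\{s\ge1\}$. After subtracting $c\,dG$ from the $1$-form, the remainder is the differential, along $f'_{z,t}(Q)$, of a function $H_{z,t}$ with compact support in $U$. The Hamiltonian field of $G$ is $O(e^{-s})$, so the flow of $H_{z,t}+cG$ is complete. Its time-one map $g_z$ preserves $\omega_z$, is the identity near $V\setminus U$, and restricts to $f'_{z,1}$ on $Q$.

Near $Q(5a/4)\times\{0\}$ the symplectic map $g_z^{-1}\circ\nu$ fixes the zero section. Its normal derivative is a null-homotopic map to $SL(2,\R)$. By the uniqueness of tubular neighbourhoods and Moser's argument, it is joined to the identity by symplectic germs fixing the zero section, smoothly in $z$. The generating Hamiltonians can be taken to vanish to second order there, so after being cut off they still fix $Q$ pointwise. Composing $g_z$ with their flow, we may assume $g_z=\nu$ near $Q(a)\times\{0\}$.

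Put $i_z=g_z^{-1}\circ j$ on $Q(a)\times R$. These symplectic embeddings agree with $j$ near $\{q\le0\}$ and send $\{q>0\}$ into $U$. By (2),
\begin{equation}
i_z^{-1}(Q)=Q(a)\times\{w_0\},\qquad i_z(x,w_0+w)=(x,w)\ \mbox{ for small }w.
\end{equation}

\step{5} Let $V^\sharp$ be obtained from $V$ by replacing $\R\times B$ with the symplectization $\R\times B^\sharp$. Thus $Q$ is removed and, over $\R\times\Int D(2a)$, the coordinate $P=e^s\rho$ is continued to all negative values. In the same way, let $R^\sharp$ be obtained from $R\setminus\{w_0\}$ by continuing the polar coordinate $P$ about $w_0$ to all negative values. This attaches a cylinder of infinite area. By (3) the maps $i_z$ extend to symplectic embeddings $Q(a)\times R^\sharp\to V^\sharp$.

Embed the half-strip $[-a,a]\times[-a,\infty)$ in $R^\sharp$ so that the embedding is the identity near $\{q\le0\}$, sends $\{q>0\}$ off $R\cap\{q\le0\}$, and for large $q$ runs down the cylinder with $P$ and $\theta$ affine in $(p,q)$. The area form pulls back to $m\,dp\wedge dq$, where $m>0$ is constant for large $q$. Taking $\int_0^qm\,dq$ as the new second coordinate makes the embedding area preserving. We thus obtain symplectic embeddings
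\[
Q(a)\times[-a,a]^2\to(V^\sharp,\omega_z).
\]
The union of their images is compact, so it meets $\R\times B^\sharp$ inside $\R\times C'$ for a compact $C'\subset B^\sharp$. Apply Lemma 2.5 to $C'$. The resulting contact embedding induces a symplectic embedding of a neighbourhood of $\R\times(C'\cup\partial B)$ into $T$, which extends by the identity on $V\setminus T$. Composing with it gives the maps $j_z$.\eop

\head{Proposition 3.2}{\it Let $V$ be connected, let $Y=S^{2n-1}$, and let $\Sigma=Y\times(-1,2]$ be properly embedded in $V$, with second coordinate $r$. Let $\omega_z$, $z\in D^k$, be symplectic forms on $V$ with a common overtwisted tube disjoint from $\Sigma$. Let $\sigma_z$ be symplectic forms on $\Sigma$ with $\sigma_z=\omega_z$ near $\{r\le0\}$. Then there is a compactly supported family of isotopies $\phi_{z,t}$, trivial near $\{r\le0\}$ and on a smaller overtwisted tube, such that $\phi_{z,1}^*\omega_z=\sigma_z$ near $\{r\le1\}$.}

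\pf For $f:Y\times D^k\to[0,1]$ put $K_f=\{r\le f\}\subset\Sigma\times D^k$. Call the family $\omega_z$ {\it $f$-adapted} if it equals $\sigma_z$ near $K_f$. We prove the following claim.

{\it For each $(m_0,r_0,z_0)\in Y\times[0,1]\times D^k$ there are a neighbourhood $N$ of $(m_0,z_0)$ and $\delta>0$, depending only on the family $\sigma_z$, with this property. If $f\le f'$ are $\delta$-close to the constant $r_0$ in $C^1$ and agree outside $N$, then every $f$-adapted family as above can be made $f'$-adapted by isotopies of the required kind.}

Choose a compact convex neighbourhood $Z$ of $z_0$ in $D^k$ and Darboux charts $Q(5a)\times[-5a,5a]^2\to(\Sigma,\sigma_z)$, $z\in Z$, centred at $(m_0,r_0)$, in which $r=r_0+q$. In these charts the graph of $f$ is $\{q=g_z(x,p)\}$, where $g_z$ is $C^1$-small. Let $\psi_p$ be the flow in $M$, with $p$ as time, of the field $X$ defined by $\iota_Xd\lambda=-d_xg_z$. The map
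\[
(x,p,q)\mapsto\bigl(\psi_p(x),\,p,\,q+g_z(\psi_p(x),p)\bigr)
\]
is symplectic and $C^0$-close to the identity. Composing with it gives Darboux charts $E_z$ on $Q(4a)\times[-4a,4a]^2$ in which $K_f=\{q\le0\}$. If $N$ and $\delta$ are small, the closure of $K_{f'}\setminus K_f$ lies over the interior of $Z$ and inside $E_z(Q(a)\times[-a,a]^2)$. By isotopy extension we may conjugate by a family of diffeomorphisms supported in $\Sigma$, and so assume that over $Z$ the slice $K$ of $K_f$ and the restriction $E$ of $E_z$ to $Q(3a)\times[-3a,3a]^2$ are independent of $z$.

Take disjoint overtwisted tubes $T',T''$ inside the given one, and put $U=V\setminus(K\cup T'')$. This set is connected. Since the family is $f$-adapted, $E$ is symplectic for $\omega_z$ on $\{q\le\varepsilon\}$ for some $\varepsilon>0$. Proposition 3.1, applied with $T'$, gives $\omega_z$-symplectic embeddings $j_z$ of the box $Q(a)\times[-a,a]^2$.

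Both $j_z$ and $E$ send $\{q>0\}$ into $U$, and they agree near $\{q\le0\}$. Squeezing the box in the $q$-direction into the region where they agree joins $E$ to $j_z$ through such embeddings. Extend to isotopies $\phi_{z,t}$ with compact support in $U$. Then $\phi_{z,1}\circ E=j_z$, so $\phi_{z,1}^*\omega_z=\sigma_z$ near the union of $K$ and the image of the box under $E$. Finally replace $t$ by $\chi(z)t$, where $\chi$ is supported in the interior of $Z$ and equals $1$ near all parameters for which $f'\ne f$. This proves the claim.

Cover $Y\times D^k\times[0,1]$ by finitely many of the sets $N\times(r_0-\delta/2,r_0+\delta/2)$. Choose a partition of unity $\chi_1,\dots,\chi_l$ on $Y\times D^k$ so fine that each set ${\rm supp}\,\chi_i\times\{r\}$ lies in one of them. For a large integer $d$, the functions
\[
(c+\chi_1+\cdots+\chi_i)/d,\qquad c=0,\dots,d-1,\quad i=0,\dots,l,
\]
increase from $0$ to $1$, and the claim applies to each step.\eop

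\section{The $h$-Principle for Manifolds with an Overtwisted Tube}

\head{Theorem 4.1}{\it Let $V$ be connected of dimension $2n\ge4$, and let $\Omega$ be a closed $2$-form on $V$. Let $F_z=(\beta_z,\eta_z)$, $z\in D^k$, $k\ge0$, be formal structures which are genuine outside a compact set and for $z$ near $\partial D^k$. Suppose the $\eta_z$ have a common overtwisted tube $T$ on which all $F_z$ are genuine. Then $F_z$ is homotopic to a genuine family, by a compactly supported homotopy which is stationary for $z$ near $\partial D^k$.}\medskip

The homotopy need not be stationary on $T$. The theorem contains its relative version: to keep fixed a closed set $A$ near which the family is genuine, apply it to $V\setminus A$, provided this is connected and contains $T$.

\pf Choose a smaller overtwisted tube $T'\subset\Int T$ and a closed ball $\Delta\subset\Int T\setminus T'$ with centre $o$. Put $V'=V\setminus\{o\}$, and identify $\Delta\setminus\{o\}$ with $\Sigma=Y\times(-1,2]$.

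\step{1} There is a compact connected domain $W\subset V\setminus T'$ whose interior contains $\Delta$ and the closure of the set where some $F_z$ is not genuine. Apply (G) to $W\setminus\{o\}$. This gives a homotopy $G_{z,t}$ on $V'$, supported in $W$ and stationary for $z$ near $\partial D^k$, from $F_z$ to a genuine family with $1$-forms $\beta_z^1$.

\step{2} Near $\Sigma$, the family $G_{z,t}$ is genuine for $(z,t)$ near the boundary of $D^k\times[0,1]$. By (G) it is homotopic there, relative to this boundary, to a genuine family. Reversing $t$, we obtain $1$-forms $b_{z,t}$ on $\Sigma$ such that all $\Omega+db_{z,t}$ are symplectic and
\[
b_{z,0}=\beta_z^1,\qquad b_{z,1}=\beta_z,\qquad b_{z,t}=\beta_z\ \mbox{ for $z$ near }\partial D^k.
\]

\step{3} We extend this path from $\{r\le0\}$ to $V'$. Let $\chi(r)$ be $1$ for $r\le1/4$ and $0$ for $r\ge3/4$. Choose $0=t_0<\dots<t_d=1$ so finely that
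\begin{equation}
\Omega+db_{z,t_i}+d\bigl(\chi\,(b_{z,t}-b_{z,t_i})\bigr),\qquad t_i\le t\le t_{i+1},
\end{equation}
is always symplectic on $\Sigma$.

Suppose we have reached a genuine family on $V'$ which has a common overtwisted tube inside $T'$, and whose $1$-forms equal $b_{z,t_i}$ near $\{r\le0\}$. For $i=0$ this is the family $\beta^1_z$. By Proposition 3.2 and (1) we can deform it, without changing it near $\{r\le0\}$, until its $2$-forms equal $\Omega+db_{z,t_i}$ on $\{r\le1\}$. Then we add $\chi\,(b_{z,t}-b_{z,t_i})$ to its $1$-forms, for $t_i\le t\le t_{i+1}$. By (4) this is a path of genuine structures, and its endpoint satisfies the same assumption for $i+1$.

After $d$ steps we have a genuine family on $V'$ which equals $F_z$ near $\{r\le0\}$. Therefore it extends over $o$.

\step{4} Steps 1 and 3 together give a homotopy on $V'$, supported in a compact subset of $V$. On $\{r\le0\}$ it is a loop based at $F_z$, namely $G_{z,t}$ followed by a reparametrization of $b_{z,t}$. By Step 2 this family of loops has a based contraction $H_{z,t,u}$ through formal structures, where $H_{z,t,0}$ is the loop and $H_{z,t,1}=F_z$. The contraction is constant for $z$ near $\partial D^k$. On $\{r\le0\}$ replace the homotopy by $H_{z,t,u(r)}$, where $u=0$ near $r=0$ and $u=1$ for $r\le-1/2$. It now extends over $o$, and its endpoints are unchanged.

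For $z$ in a neighbourhood of $\partial D^k$ this homotopy consists of genuine structures. Stop it at a time depending on $z$, which is $0$ near $\partial D^k$ and is the final time outside that neighbourhood. This gives the required homotopy.\eop

\section{Overtwisted Negative Ends and Cobordisms with Contact Type Boundary}

In this section $n\ge3$. We show that an overtwisted negative end supplies arbitrarily long pieces of an overtwisted tube.

\head{Lemma 5.1}{\it Let $(B_0,\alpha)$ be a contact ball. There is a $1$-form $\Lambda$ on $\R\times B_0$, with $d\Lambda$ symplectic, which equals $e^s\alpha$ for $s\gg0$ and over a neighbourhood of $\partial B_0$, and equals $e^s\alpha'$ for $s\ll0$, where $\alpha'$ is overtwisted.}

\pf Complete the cobordism (C) to $\R\times S^{2n-1}$. The Liouville flow expands volume, so some trajectory runs from the negative end to the positive end. The nearby trajectories form a tube $\R\times B'\to\R\times S^{2n-1}$, which is the inclusion for $s\gg0$; here $B'$ is a small ball in the standard sphere.

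After shrinking $B'$, this embedding extends to a diffeomorphism of $\R\times S^{2n-1}$ which is the identity for $s\gg0$ and commutes with translations for $s\ll0$. Indeed, at the negative end we use the disc theorem. In between, the core line is unknotted by general position, and a twist of its framing is absorbed by a loop of rotations about the centre of $B'$.

The pulled back Liouville form is standard on $\R\times B'$ and for $s\gg0$. For $s\ll0$ it is the symplectization form of an overtwisted contact form, which is overtwisted outside $B'$ if $B'$ is small. The standard sphere minus a point is the standard $\R^{2n-1}$, so a neighbourhood of $S^{2n-1}\setminus\Int B'$ has a contact embedding into $\Int B_0$. Transplant the form by the induced map of symplectizations, and extend it by $e^s\alpha$.\eop

\head{Lemma 5.2}{\it Let $B_0$ and $B_1$ be disjoint closed balls in the interior of a contact ball $(B_-,\alpha)$, with $B_1$ overtwisted. Let $\alpha'$ be given by Lemma 5.1. For every $L>0$ there is a path of $1$-forms $\mu_t$, with $\mu_0=0$ and with compact support in the interior of
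\[
(\R\times B_0)\cup((-\infty,-L]\times B_-),
\]
such that all $d(e^s\alpha+\mu_t)$ are symplectic, and $e^s\alpha+\mu_1=e^s\alpha'$ on $[-L,L]\times B_0$.}

\pf Extend $\Lambda$ by $e^s\alpha$, and $\alpha'$ by $\alpha$, over $B_-$. A nondegenerate $2$-form $e^s(ds\wedge a_s+b_s)$ on $\R\times B_-$ is the same as a path of pairs $(a_s,b_s)$ with $a_s\wedge b_s^{n-1}\ne0$. Up to contractible choices this is a path of almost contact structures. So $d\Lambda$ gives such a path from $\alpha'$ to $\alpha$, constant outside $B_0$.

Choose disjoint overtwisted balls $B_2,B_3\subset B_1$. Apply (B2) with $A=\partial B_-\cup B_2$ and with a disc in $B_3$. It deforms our path into a path of contact forms $\alpha_u$. Below the region where $\Lambda$ differs from $e^s\alpha'$, replace $\Lambda$ by $e^s\alpha_{u(s)}$, where $\alpha_{u(s)}$ traverses this path backwards, from $\alpha$ to $\alpha'$, as $s$ increases. If it does so slowly, we get a form $\Lambda'$ with $d\Lambda'$ symplectic. This form equals $e^s\alpha$ on $\R\times B_2$ and outside a compact subset of $\R\times\Int B_-$. By construction $d\Lambda'$ is homotopic to $d(e^s\alpha)$ through nondegenerate forms, with compact support and relative to $\R\times B_2$.

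Theorem 4.1, with $k=1$ and $\Omega=0$, now gives a compactly supported path of Liouville forms from $e^s\alpha$ to $\Lambda'$. Pulling back by $s\mapsto s+c$ and multiplying by $e^{-c}$ fixes $e^s\alpha$. For large $c$ it moves the support of this path into $\{s<-L\}$. The final form consists of the slow part below and a translate of $\Lambda$ above, separated by a region where it equals $e^s\alpha'$. Translate the upper part upwards in the same way, until it lies above $s=L$. This changes the form only in a compact subset of $\R\times\Int B_0$.\eop

\head{Theorem 5.3}{\it Let $V$ be connected of dimension $2n\ge6$, and let $\Omega$ be a closed $2$-form on $V$. Let $F_z=(\beta_z,\eta_z)$, $z\in D^k$, $k\ge0$, be formal structures which are genuine outside a compact set and for $z$ near $\partial D^k$. Suppose the $\eta_z$ have in common an overtwisted negative half-tube and a positive half-tube disjoint from it. Then $F_z$ is homotopic to a genuine family, by a compactly supported homotopy which is stationary for $z$ near $\partial D^k$.}

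\pf As at the end of the proof of Theorem 4.1, it is enough that the homotopy be genuine for $z$ near $\partial D^k$. Shorten the half-tubes so that $F_z$ is genuine near them, and write them as $(-\infty,0]\times B_-$ and $[1,\infty)\times B_+$. Let $\alpha$ be the form on $B_-$.

By Darboux's theorem for contact forms, a small ball $B_0\subset\Int B_-$, disjoint from an overtwisted ball $B_1$, can be identified with a ball in $B_+$. Since $V$ is connected and oriented, after shrinking $B_0$ we can join the two half-tubes over $B_0$, through their complement, to a smooth proper embedding of $\R\times B_0$. Let $\ell$ be its core line, and put $\omega=d(e^s\alpha)$ on it.

Since $\pi_1\mathcal J=0$, Lemma 2.3 applies with $C=D^k\times\{s\notin(0,1)\}$ and $Z'=\partial D^k$. Deform $F_z$ by the resulting isotopies, using (1), and then deform $\eta_z$ linearly to $\omega$ near $\ell$. After shrinking $B_0$ again, we have $\eta_z=\omega$ on $\R\times B_0$. There the closed form $\omega-\Omega-d\beta_z$ vanishes for large $|s|$ and for $z$ near $\partial D^k$. It has a primitive with the same properties. Adding a compactly supported extension of this primitive to $\beta_z$, we may assume that all $F_z$ are genuine on $\R\times B_0$.

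Let $F'_z$ be obtained by adding $(\mu,d\mu)$ to $F_z$, where $\mu=e^s(\alpha'-\alpha)$ on $\R\times B_0$ and $\mu=0$ elsewhere. This family has the overtwisted tube $\R\times B_0$. Theorem 4.1 makes it genuine by a homotopy with compact support $K$. Choose $L$ so large that $K$ misses $(-\infty,-L]\times B_-$ and meets $\R\times B_0$ only in $\{|s|<L\}$, and so that $\eta_z=d(e^s\alpha)$ on $(-\infty,-L]\times B_-$.

Now deform $F_z$ by adding $(\mu_t,d\mu_t)$ from Lemma 5.2. The result agrees with $F'_z$ near $K$ and is genuine outside $K$. So we may continue with the homotopy supported in $K$, and we arrive at a genuine family.\eop

From now on, spaces of objects which are standard outside some compact set carry the direct limit topology. Their homotopy groups are computed by compactly supported smooth families.

\head{Corollary 5.4}{\it Let $W$ be a compact connected cobordism of dimension $2n\ge6$ between nonempty contact manifolds $(Y_\pm,\alpha_\pm)$, where some component of $Y_-$ is overtwisted. Let $\widehat W$ be $W$ with cylindrical ends attached. Then $\lambda\mapsto d\lambda$ is a weak homotopy equivalence from the space of Liouville forms on $\widehat W$ equal to $e^s\alpha_\pm$ outside a compact set, to the space of nondegenerate $2$-forms equal to $d(e^s\alpha_\pm)$ outside a compact set.

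In particular, if $d\lambda_0$ and $d\lambda_1$ are homotopic in the second space, then there is a compactly supported isotopy $\phi_t$ such that $\phi_1^*\lambda_1-\lambda_0$ is the differential of a function with compact support.}

\pf Apply Theorem 5.3 with $\Omega=0$, noting that the $1$-forms $\beta$ of formal structures form an affine space. The last statement follows from Moser's argument.\eop

Surjectivity on $\pi_0$ is the existence theorem of [EMu] in these dimensions. Injectivity on $\pi_0$ shows, for example, that if a formal class contains a Weinstein structure, then every Liouville structure in that class is homotopic to it.

\head{Remark 5.5} Theorem 5.3 is false for $n=2$, since the analogue of (C) fails there ([EMu, \S1]). It is also false without the positive half-tube, since a compactly supported homotopy cannot change the total volume $\int(\Omega+d\beta)^n$, which might be negative. We do not treat here the uniqueness problem for forms of finite volume.

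\section{Flexibility of the Loops in the Group of Hamiltonian Diffeomorphisms with Compact Support}

Call a connected symplectic manifold $(V,\omega)$ {\it overtwisted at infinity} if one of the following holds:
\begin{description}
\item[(a)] it contains an overtwisted tube outside every compact set;
\item[(b)] $2n\ge6$, and it contains an overtwisted negative half-tube and a disjoint positive half-tube.
\end{description}
Case (b) includes the completion of every symplectic cobordism of dimension at least six with overtwisted negative boundary and nonempty positive boundary. Case (a) includes the symplectization of every connected open contact manifold which is overtwisted outside each compact set, and so it includes a symplectic form on $\R^4$.

Let $\mathcal S$ be the space of symplectic forms $\omega+d\beta$ with $\beta$ compactly supported. Let $\mathcal N$ be the space of nondegenerate $2$-forms equal to $\omega$ outside a compact set. It is a space of sections of a bundle with fibre $\mathcal J\simeq SO(2n)/U(n)$. Put $\mathcal G={\rm Symp}^c(V,\omega)\cap{\rm Diff}^c_0(V)$.

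\head{Theorem 6.1}{\it If $(V,\omega)$ is overtwisted at infinity, then $\mathcal S\hookrightarrow\mathcal N$ is a weak homotopy equivalence. The group $\mathcal G$ is weakly homotopy equivalent to the homotopy fibre over $\omega$ of the map ${\rm Diff}^c_0(V)\to\mathcal N$, $\phi\mapsto\phi^*\omega$. In particular there is an exact sequence
\begin{equation}
\cdots\to\pi_{k+1}(\mathcal N)\to\pi_k(\mathcal G)\to\pi_k({\rm Diff}^c_0(V))\to\pi_k(\mathcal N)\to\cdots.
\end{equation}}

\pf Let $\eta_z$, $z\in D^k$, be a family in $\mathcal N$ which lies in $\mathcal S$ for $z$ near $\partial D^k$. For those $z$ choose compactly supported primitives $\beta_z$ of $\eta_z-\omega$ smoothly, and extend them over $D^k$. There is a tube, or a pair of half-tubes, outside the common support. So Theorem 4.1 or Theorem 5.3, with $\Omega=\omega$, deforms the family into $\mathcal S$ relative to $\partial D^k$. This proves the first claim. By Moser's argument, ${\rm Diff}^c_0(V)\to\mathcal S$ is a Serre fibration over the component of $\omega$, with fibre $\mathcal G$. The other claims follow.\eop

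For a loop $\phi$ in ${\rm Diff}^c_0(V)$ based at the identity and generated by $X_t$, the form $\int_0^1\phi_t^*\iota_{X_t}\omega\,dt$ is closed. Its class ${\rm Flux}(\phi)\in H^1_c(V,\R)$ depends only on the homotopy class of $\phi$, and for a symplectic loop it is the usual flux.

\head{Corollary 6.2}{\it Let $(V,\omega)$ be overtwisted at infinity. A loop $\phi$ in ${\rm Diff}^c_0(V)$ is homotopic to a loop in ${\rm Ham}^c(V,\omega)$ if and only if the loop $\phi_t^*\omega$ is contractible in $\mathcal N$ and ${\rm Flux}(\phi)=0$.}

\pf By (5), the first condition says exactly that $\phi$ is homotopic to a symplectic loop. A compactly supported symplectic loop is homotopic to a Hamiltonian one if and only if its flux vanishes ([McSa, Chapter 10], [Lu, \S6]).\eop

The relative form of the $h$-principle also settles the embedding problem for these manifolds.

\head{Corollary 6.3}{\it Let $(V,\omega)$ be overtwisted at infinity, and let $X\subset V$ be a compact domain with connected complement. Let $\sigma$ be a symplectic form on $X$ which is cohomologous to $\omega|_X$ and homotopic to it through nondegenerate forms. Then the inclusion of $X$ is isotopic to a symplectic embedding $(X,\sigma)\to(V,\omega)$.}

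\pf Choose a compactly supported $\beta$ with $\omega+d\beta=\sigma$ near $X$. Cutting off the given homotopy, choose $\eta$ in the component of $\omega$ in $\mathcal N$, with $\eta=\sigma$ near $X$. Apply Theorem 4.1 or Theorem 5.3, with $k=0$, to $(\beta,\eta)$ on $V\setminus X$. We get $\omega'\in\mathcal S$ which equals $\sigma$ on $X$ and is homotopic to $\omega$ in $\mathcal N$. By Theorem 6.1 and Moser's argument, $\omega'=\phi^*\omega$ for some $\phi\in{\rm Diff}^c_0(V)$. Restrict $\phi$ to $X$.\eop

\head{Example 6.4} Let $n\ge3$, and consider the Lie group $N=T^2\times S^3\times T^{2n-5}$. Let $u:S^1\times T^2\to S^3$ have degree one and be equal to $1$ outside a small ball disjoint from $\{0\}\times T^2$. Put
\[
\phi_t(\theta,g,x)=(\theta,\,u(t,\theta)g,\,x).
\]
Let $V$ be $N$ minus two points outside the support of this loop, and let $\eta$ be a left-invariant nondegenerate $2$-form. By [BEM] we can deform $\eta$ near the two punctures so that they become a negative and a positive cylindrical end over overtwisted spheres. By Corollary 5.4 the resulting form is homotopic, with compact support, to an exact symplectic form $\omega=d\lambda$.

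In the left-invariant frame we have $d\phi_t=1+A_t$, where $A_t$ maps the $T^2$-directions to the $S^3$-directions and kills the others. So the invertible matrices $1+\tau A_t$ contract the loop $\phi_t^*\eta$ in $\mathcal N$. Hence $\phi_t^*\omega$ is also contractible. Moreover
\[
\int_0^1\phi_t^*\iota_{X_t}d\lambda\,dt=-d\int_0^1\phi_t^*(\lambda(X_t))\,dt,
\]
so the flux vanishes. By Corollary 6.2, $\phi$ is homotopic to a Hamiltonian loop with compact support.

On the other hand, the normalized volume form of $S^3$ integrates to $\pm1$ over the trace of $T^2\times\{1\}\times\{x\}$, for generic $x$. Thus $\partial_\phi\ne0$ on $H_2(V,\mathbb{Q})$. Since $\omega$ is exact and $V$ has finitely generated homology, all the hypotheses of [Lu, Theorem 6.1] hold except geometric boundedness. That hypothesis therefore cannot be dropped, even for manifolds with cylindrical ends.

\end{document}
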